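\documentclass[preprint,aps,amsmath,amssymb,pre]{revtex4}
\begin{document}
\title{Existence of a tricritical point in the hard core athermal gas with two kinds of particles on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Mixtures of hard particles are among the simplest systems in which entropy alone can change the order of a phase transition. For the lattice gas of small particles, which exclude only their own site, and large ones, which also exclude the first neighbors, a tricritical point has been predicted by series expansions, by the Bethe lattice solution and by transfer matrix extrapolations. We prove that it exists on the square lattice. The fluid-solid transition is continuous when the activity $z_1$ of the small particles is low. When $z_1$ is high it is discontinuous, and occurs at a single activity $z_2\sim z_1^2$ of the large particles. A connected set of continuous transitions extends from the axis $z_1=0$ to a point which is a limit of discontinuous transitions, and the jumps of the order parameter and of the densities vanish as this point is approached. Critical end points are excluded at all activities. The proof rests on an inequality which compares an event with its translate by one lattice step. Uniqueness of the tricritical point is not proved.
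\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
Particles which interact only through their hard cores can order, although no energy is gained by doing so. In a mixture there is a second entropic effect. Two large particles leave more room for the small ones when they are close together, and so they attract each other effectively \cite{ao54}. This depletion attraction may change both the location and the nature of the ordering transition.

On a lattice, the basic example of entropic ordering is the gas with first neighbor exclusion. Dobrushin proved that at high activity its particles prefer one of two sublattices \cite{d68}. On the square lattice, transfer matrix calculations find a continuous transition of the Ising class at an activity close to $3.796$ \cite{gb02}.

Let the activity of these large particles be $z_2$, and add small particles, of activity $z_1$, which exclude only their own site. Poland studied this mixture on the square lattice by series expansions and predicted a tricritical point \cite{p84}. A related adsorption model was considered by Liu and Evans \cite{le01}. Oliveira and Stilck solved the mixture on the Bethe lattice, where they found a critical line, a tricritical point, and a coexistence line with $z_2\approx z_1^2$ at high activities \cite{os11}. Their later transfer matrix study of the square lattice placed the tricritical point at $z_1\approx3.554$, $z_2\approx16.58$ \cite{os15}, and the same scenario was obtained on a Husimi lattice of cubes \cite{ro19}. For the square lattice, all this evidence comes from approximations or extrapolations.

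Some rigorous results are known for related problems. A modified mixture can be mapped on the Ising model \cite{fl92}, and the case $z_2=z_1^2$ has been analyzed on trees \cite{gmrt11}. At high activities there are general methods for proving crystallization \cite{h26} and discontinuous transitions \cite{ks82,gz01}, but they do not reach the region where the transition changes its order. The closest result is that of Gunaratnam, Krachun and Panagiotis, who proved that the Blume-Capel model has a tricritical point \cite{gkp24}. They use a random-cluster representation, which comes from the spin reversal symmetry. In the mixture the two solids are related by a translation instead, and we know of no such representation.

Here we prove that the mixture has a tricritical point on the square lattice. The missing symmetry is replaced by an inequality between an event and its translate by one lattice step. The idea of shifting a domain by one step goes back to the contour argument of Ref.~\cite{d68}. We combine this inequality with reflection positivity and with a renormalization of crossing probabilities in strips. The renormalization is modeled on the one developed for the random-cluster model by Duminil-Copin, Sidoravicius and Tassion \cite{dst17,dt20}.

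Section \ref{defsol} contains the definition of the model and the inequalities we need. The phase diagram is obtained in section \ref{thermod}, and section \ref{concl} discusses what remains open. The renormalization is carried out in the appendix.

\section{Definition of the model and comparison of its states on the square lattice}
\label{defsol}

We draw the lattice rotated by $45^\circ$. Its sites are the points $(x,y)\in\mathbb Z^2$ with $x+y$ even, and first neighbors differ by $(\pm1,\pm1)$. Sites with odd coordinates form sublattice $A$ and those with even coordinates form sublattice $B$. Each is a square lattice of spacing 2, and the translation $\tau$ by $(1,1)$ exchanges them. We set $\sigma_i=0,1,2$ if site $i$ is empty, holds a small particle or holds a large one. The corresponding weights are $1,z_1,z_2$, and first neighbors must satisfy
\begin{equation}
\sigma_i+\sigma_j\le2 .
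\end{equation}
We assume $z_1,z_2>0$ and write $z=(z_1,z_2)$. A state is an infinite volume Gibbs measure, and $\Lambda_n=[-n,n]^2$ with $n$ even.

We write $\sigma\preceq\sigma'$ if $\sigma_i\le\sigma'_i$ on $A$ and $\sigma_i\ge\sigma'_i$ on $B$. For measures, $\mu\preceq\mu'$ means that $\mu(E)\le\mu'(E)$ for all events $E$ which are increasing in this order. The allowed configurations are closed under sitewise maxima and minima, and the weights factorize. The FKG and Holley inequalities \cite{ghm01} therefore hold, in the following form. Restrict each $\sigma_i$ in a finite set to an interval of $\{0,1,2\}$, as a boundary condition does. Then increasing events are positively correlated, and raising the intervals in the order $\preceq$ raises the measure.

The standard consequences follow. Let $\mu^+_\Lambda$ be the measure with the highest boundary condition, that is, large particles on $A$ and vacancies on $B$. As $\Lambda$ grows it decreases to a state $\mu^+$. This state has a trivial tail, satisfies the FKG inequality, and is invariant under the symmetries which preserve the sublattices. Its translate by $\tau$ is denoted by $\mu^-$, and all states lie between $\mu^-$ and $\mu^+$. The order parameter is
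\begin{equation}
\psi(z)=\mu^+(\sigma_a=2)-\mu^+(\sigma_b=2),\qquad a\in A,\ b\in B .
\end{equation}
It is a decreasing limit of continuous functions, and hence upper semicontinuous. If $\psi=0$, the large particles coincide in an ordered coupling of $\mu^+$ and $\mu^-$. Given the large particles, the small ones occupy the available sites independently, with probability $z_1/(1+z_1)$. Thus $\psi=0$ exactly when the state is unique.

We call $z$ a fluid point if $\psi(z)=0$, and define the solid region as $S=\{z:\psi(z)>0\}$. The transition points form its boundary $T$. The transition is discontinuous on $D=T\cap S$ and continuous on $T\setminus D$. At a continuous transition point, all states at nearby activities converge to the unique state, by compactness, so no local observable has a jump.

Three kinds of paths will be used:
\begin{itemize}
\item a $+$ path consists of empty $B$ sites and has steps of length 2;
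\item a $-$ path consists of empty $A$ sites and has steps of length 2;
\item an occupied path consists of occupied $B$ sites and has steps of length 2 or $2\sqrt2$.
\end{itemize}
The existence of a $+$ path is an increasing event, while the other two are decreasing. The $+$ paths and the occupied paths are dual, as in site percolation. They cannot cross each other, and a rectangle with corners in $B$ has either a $+$ crossing in one direction or an occupied crossing in the other. A $+$ circuit imposes the highest boundary condition on its interior, and a $-$ circuit the lowest.

An occupied circuit does neither, since it may surround a fluid of small particles. We now show that it cannot favor sublattice $A$. For a finite $U\subset B$, let $\widehat U$ consist of $U$ and its first neighbors. Let $U^\circ$ consist of $U$ and the $A$ sites whose four neighbors are all in $U$. Let $\nu$ be the measure on $\widehat U$ with any boundary condition in which the sites of $B\setminus U$ at distance 2 from $U$ are occupied. We claim that
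\begin{equation}
\nu(E)\le\nu(\tau E)
\label{shift}
\end{equation}
for every increasing event $E$ which depends only on $U^\circ$. Notice that $\tau E$ is decreasing and depends only on $\widehat U$.

To prove this, let $\pi_V$ be the measure in which small particles are allowed everywhere and large ones only in the finite set $V$, and take $V=U^\circ$. Going around the four neighbors of a site of $\widehat U\setminus V$, we find one which is outside $U$ and at distance 2 from $U$, and is therefore occupied. So $\nu$ restricts each of these $A$ sites to $\{0,1\}$ or to $\{0\}$, and imposes nothing on $V$. The marginal of $\pi_V$ on $\widehat U$ restricts all of them to $\{0,1\}$. Hence $\nu\preceq\pi_V$. Next, $\tau^{-1}V$ contains all the $A$ sites of $V$, and all its $B$ sites belong to $V$. Hence $\pi_V\preceq\pi_{\tau^{-1}V}$. Together these give
\begin{equation}
\nu(E)\le\pi_V(E)\le\pi_{\tau^{-1}V}(E)=\pi_V(\tau E)\le\nu(\tau E).
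\end{equation}

We apply Eq.~(\ref{shift}) to a random set. Take a square or a cylinder whose boundary consists of $B$ sites. Explore it from the boundary along paths with steps of length 2 whose sites, except possibly the last, are empty. Let $U$ be the set of its $B$ sites which are not reached. The exploration does not examine $\widehat U$, and it leaves a boundary condition of the required kind. For any Gibbs measure $P$ and any increasing $E$ which depends on a set $\Delta$, it follows that
\begin{equation}
P(E\text{ and }\Delta\subset U^\circ)\le P(\tau E).
\label{shift2}
\end{equation}
Take $P=\mu^+$, $E=\{\sigma_a=2\}$ and the square $\Lambda_n$. If all $+$ paths are finite, the probability that $a\in U^\circ$ tends to one as $n\to\infty$. Therefore
\begin{equation}
\mu^+(\text{there is an infinite $+$ path})=0\quad\Longrightarrow\quad\psi=0 .
\label{perc}
\end{equation}

Our second tool is the chessboard estimate \cite{fils78,b09}. Consider the torus of side $M$, where $M$ runs through the factorials so that all divisibility conditions below hold. Rows and columns of $B$ sites separate the lattice, so the measure is reflection positive with respect to them. Let $E$ be an event in a rectangle with corners in $B$. Successive reflections in the sides give $N$ copies of $E$, in rectangles which tile the torus. Let $\zeta_M(E)^N$ be the probability that all of them occur. The estimate states that any $n$ copies occur together with probability at most $\zeta_M(E)^n$, and that $\zeta_M$ is subadditive in $E$. We set $\zeta(E)=\liminf_M\zeta_M(E)$. Changing the logarithms of the weights by at most $g$ changes $\zeta_M(E)$ by a factor of at most $e^{Cg}$, where $C$ depends only on the rectangle. In particular $\zeta(E)$ is continuous in $z$.

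The estimate passes to $\mu^+$:
\begin{equation}
\mu^+(\text{$n$ given copies of $E$ occur})\le\zeta(E)^n .
\label{chess}
\end{equation}
Indeed, include the weight $\exp[g(\sum_A\sigma_i-\sum_B\sigma_i)]$ with $g>0$, which preserves reflection positivity. Take a limit of the torus measures along a sequence which attains $\zeta(E)$. By convexity of the pressure in $g$, the mean of $\sigma_a-\sigma_b$ in this limit is at least its mean in $\mu^+$. A further limit $g\to0$ gives a state which has the same property and obeys Eq.~(\ref{chess}). This state lies below $\mu^+$, so it equals $\mu^+$.

Now tile the plane by squares of side $L$ with corners in $B$. A domino is the union of two squares with a common side. It is called bad if its two long sides are joined, inside it, both by a $+$ path and by an occupied path. Let $\zeta_L^{\rm bad}$ be the value of $\zeta$ for this event. The main estimate of this paper, proved in the appendix, is
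\begin{equation}
\lim_{L\to\infty}\zeta_L^{\rm bad}=0\qquad\text{for every }z\in S .
\label{key}
\end{equation}

A small value of $\zeta_L^{\rm bad}$, at any activities, has the following consequence. Call two dominoes adjacent if they are perpendicular and share a square, so that the dominoes form a square lattice. By duality, a good domino is crossed lengthwise by a $+$ path or by an occupied path. The lengthwise crossings of adjacent dominoes cross each other, so they are of the same kind and are connected. The dominoes fall into four families, each of which tiles the plane. By Eq.~(\ref{chess}), any $n$ of them are all bad with probability at most $(\zeta_L^{\rm bad})^{n/4}$.

The usual counting of contours then gives an absolute constant $\zeta_*>0$ with these properties. If $\zeta_L^{\rm bad}<\zeta_*$, the good dominoes have a unique infinite cluster. A given domino misses this cluster with probability $O[(\zeta_L^{\rm bad})^{1/4}]$, and the cluster contains circuits in large annuli with probability tending to one. The kind of crossing it carries is not random, because $\mu^+$ has a trivial tail. We say accordingly that $z$ is of $+$ type or of occupied type. In both cases
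\begin{equation}
\mu^+(\text{a circuit of that kind surrounds $\Lambda_n$ inside $\Lambda_{3n}$})\ge1-\epsilon(n/L),
\label{circ}
\end{equation}
where $\epsilon(r)\to0$ as $r\to\infty$, and $\epsilon$ does not depend on $z$. By Eq.~(\ref{perc}), points of occupied type are fluid points.

\section{Thermodynamic behavior of the model}
\label{thermod}

We call a point tricritical if it is a continuous transition point and a limit of discontinuous ones. The state is unique at such a point, so all jumps vanish as it is approached. Let $\rho_1$ and $\rho_2$ be the numbers of small and large particles per site. We will prove the following statements.
\begin{enumerate}
\item[(i)] The state $\mu^+$ is a continuous function of $z\in S$, and $D$ is open in $T$. Thus there is no critical end point, that is, no discontinuous transition point at which continuous ones accumulate. At every point of $D$ the two solids coexist with a translation invariant state $\mu^0$, singular with respect to both.
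\item[(ii)] There is $\varepsilon>0$ such that, for each $z_1<\varepsilon$, transition points exist and all of them are continuous. The functions $\psi,\rho_1,\rho_2$ are continuous in this whole region.
\item[(iii)] There is $W_0$ such that, for each $z_1>W_0$, there is exactly one transition point $z_2^*(z_1)$, and it is discontinuous. The function $z_2^*$ is continuous. As $z_1\to\infty$ we have $z_2^*/z_1^2\to1$, and the coexisting densities $(\rho_1,\rho_2)$ tend to $(1,0)$ in the fluid and to $(0,1/2)$ in the solid.
\item[(iv)] There is a tricritical point. It is joined to the axis $z_1=0$ by a compact connected set whose points off the axis are all continuous transition points.
\end{enumerate}

We begin with (i). Fix $z\in S$. By Eq.~(\ref{key}) and continuity, there is an $L$ for which $\zeta_L^{\rm bad}<\zeta_*$ in a neighborhood of $z$. Let $z'$ be a point of $+$ type in this neighborhood, and let $E$ be an increasing event in $\Lambda_n$. Conditioning on the outermost circuit in Eq.~(\ref{circ}), we find at $z'$
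\begin{equation}
[1-\epsilon(n/L)]\,\mu^+_{\Lambda_{3n}}(E)\le\mu^+(E)\le\mu^+_{\Lambda_{3n}}(E).
\end{equation}
So $\mu^+(E)$ is a uniform limit of continuous functions on the set of points of $+$ type, which includes all solid points of the neighborhood. This proves the continuity on $S$. In a smaller neighborhood, every point is then either of occupied type, with $\psi=0$, or of $+$ type, with $\psi\ge\psi(z)/2$. The transition points there are limits of solid points, so by upper semicontinuity they belong to $D$. Hence $D$ is open in $T$.

If $z\in D$, approach it by fluid points and let $\mu^0$ be a limit of their unique states. It is a state at $z$, invariant under all translations. These fluid points are of occupied type, so $\mu^0$ inherits Eq.~(\ref{circ}) for occupied circuits. Almost surely it has no infinite $+$ path, and by translation invariance no infinite $-$ path. On the other hand, $\mu^+$ has an infinite $+$ path and $\mu^-$ an infinite $-$ path, almost surely. This completes the proof of (i).

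We next consider $z_1\ll1$, with $z_2$ in a fixed compact interval of $(0,\infty)$, and show that $\mu^0$ cannot exist. Suppose $z\in D$, and draw $\sigma$ from $\mu^+$ and $\sigma'$ from $\mu^0$ independently. With positive probability there is an infinite path of first neighbors on which $\sigma_i\succ\sigma'_i$. This is the disagreement argument of Refs.~\cite{vdb93,bs94}. If there were no such path, an exploration from the boundary of a large square would stop, with probability close to one, at a boundary on which $\sigma\preceq\sigma'$ and which encloses any given finite set. This would imply $\mu^+\preceq\mu^0$, which is false.

On the infinite path, the $A$ sites are occupied in $\sigma$ and the $B$ sites are occupied in $\sigma'$. We compare this with an auxiliary percolation problem. Let each $A$ site be open independently with probability $p$. Let a $B$ site be open if it holds a large particle of $\sigma'$ or carries a mark, the marks being placed independently with probability $s$. Let $\theta_n(p,s)$ be the probability that an open path joins a given site to the boundary of $\Lambda_n$. Conditioning $\sigma$ on sublattice $B$, and $\sigma'$ on its large particles, shows that for a suitable starting site
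\begin{equation}
\inf_n\theta_n(p_0,s_0)>0,\qquad p_0=\frac{z_1+z_2}{1+z_1+z_2},\qquad s_0=\frac{z_1}{1+z_1}.
\end{equation}

We remove the marks by the method of Aizenman and Grimmett \cite{ag91}. A site is pivotal if the connection holds when it is open and fails when it is closed. By Russo's formula, $\partial_p\theta_n$ is the mean number of pivotal $A$ sites, and $\partial_s\theta_n$ is at most the mean number of pivotal $B$ sites. Whether $b\in B$ is pivotal does not depend on the values of $\sigma'$ at $b$ and at its four neighbors. Given the rest of $\sigma'$, the site $b$ holds a large particle with probability at least $\kappa=z_2/(1+z_1+z_2)^5$. If it does and is pivotal, closing its four neighbors one at a time destroys the connection, so at some stage one of them is pivotal. Any prescribed values at these four sites have probability at least $\min(p,1-p)^4$. Summing over $b$ gives
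\begin{equation}
\partial_s\theta_n\le\frac{4}{\kappa\,\min(p,1-p)^4}\,\partial_p\theta_n .
\end{equation}
For $z_1\le1$ and $p_0\le p\le(1+p_0)/2$, the coefficient is bounded by a constant $C$ which depends only on the interval of $z_2$. If $z_1$ is small enough, then $Cs_0\le(1-p_0)/2$, and integration gives $\theta_n(p_0+Cs_0,0)\ge\theta_n(p_0,s_0)$.

With positive probability, therefore, there is an infinite path whose $B$ sites all hold large particles of $\sigma'$. The four neighbors of each of these particles form a $-$ circuit, and consecutive circuits share a site. So $\mu^0$ has an infinite $-$ path, which is a contradiction. We conclude that $D$ has no points with $z_1$ small and $z_2$ in the given interval.

Small values of $z_2$ are fluid for every $z_1$. After summing over the small particles, the conditional probability of a large particle at a site is at most $z_2$, and it depends on only twelve other sites. By Dobrushin's uniqueness criterion \cite{d68b}, the state is unique for $z_2<1/12$.

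We now turn to large $W=\max(z_1,\sqrt{z_2})$, where we follow the usual chessboard method \cite{ks82,gz01}. Take $L=2$, so that each square has one $A$ site at its center and four $B$ sites at its corners. Call a bond saturated if $\sigma_i+\sigma_j=2$. On a torus with $N_s$ sites, the partition function is at least $W^{N_s}$. The weight of a configuration is at most $W^{\sum_i\sigma_i}$, where
\begin{equation}
\sum_i\sigma_i=\frac14\sum_{\rm bonds}(\sigma_i+\sigma_j)\le N_s-\frac14(\text{number of unsaturated bonds}).
\end{equation}
Hence each configuration of a square or a domino with an unsaturated bond has $\zeta_M\le W^{-1/4}$. If all bonds are saturated, the values at the centers and at the corners are $(2,0)$, $(1,1)$ or $(0,2)$, and the domino is good. Thus $\zeta_2^{\rm bad}\le3^8W^{-1/4}$.

It follows that, with probability tending to one as $W\to\infty$, a given square is saturated and lies in a domino of the infinite cluster. At a point of $+$ type its pattern is then $(2,0)$. At a point of occupied type its corners are occupied, and the state is unique. By translation invariance the center is then also occupied with probability close to one, so the pattern is $(1,1)$. There are therefore $W_0\ge2$ and $\delta=\delta(W)\le1/100$, with $\delta\to0$ as $W\to\infty$, such that for $W\ge W_0$ only two cases occur:
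\begin{subequations}
\label{alt}
\begin{eqnarray}
\psi\ge1-2\delta&\quad\text{and}\quad&1-\delta\le\mu^+[\text{pattern }(2,0)]\le z_2/z_1^2,\\
\psi=0&\quad\text{and}\quad&1-\delta\le\mu^+[\text{pattern }(1,1)]\le z_1^2/z_2 .
\end{eqnarray}
\end{subequations}
The upper bounds come from Eq.~(\ref{chess}), by comparing the weights of the two periodic patterns.

For $z_1\le1$, Eqs.~(\ref{alt}) show that all points with $z_2\ge W_0^2$ are solid. So transition points exist, and they lie in the interval $1/12\le z_2\le W_0^2$. We have seen that they are continuous when $z_1$ is small. Since $\mu^+$ is continuous at fluid points, and by (i) at interior points of $S$, this proves (ii).

For (iii), recall that the densities $(\rho_1,\rho_2)$ of $\mu^+$ form a subgradient of the pressure, which is a convex function of $(\ln z_1,\ln z_2)$. In particular $\rho_2$ does not decrease with $z_2$. For $z_1>W_0$ the two cases in Eqs.~(\ref{alt}) are therefore separated by a single threshold $z_2^*$, and $1-\delta\le z_2^*/z_1^2\le1/(1-\delta)$. The threshold is a solid point, by upper semicontinuity. Between a solid point $z$ and a fluid point $z'$, convexity gives
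\begin{equation}
(\rho_1-\rho_1')\ln(z_1/z_1')+(\rho_2-\rho_2')\ln(z_2/z_2')\ge0 .
\end{equation}
Here $|\rho_1-\rho_1'|\le1$ and $\rho_2-\rho_2'\ge1/3$, so $\ln z_2^*$ is a Lipschitz function of $\ln z_1$. The limiting densities are read from Eqs.~(\ref{alt}), and (iii) follows.

Finally, consider the rectangle $0\le z_1\le2W_0$, $1/13\le z_2\le8W_0^2$. Points near its bottom side are fluid and points near its top side are solid. The closure of $T$ thus separates these two sides, so it contains a compact connected set $\Gamma$ which joins the left side to the right side. On the right side $\Gamma$ lies in $D$. By (ii), on the left side it is disjoint from the closure $\overline D$.

Let $\Gamma_0$ be a connected component of $\Gamma\setminus\overline D$ which meets the left side. We use the boundary bumping theorem \cite{n92}: in a compact connected metric space, the closure of each component of a proper open subset meets the boundary of that subset. It provides a point $t\in\overline{\Gamma_0}\cap\overline D$. By (i), $D\cap\Gamma$ is open in $\Gamma$, so $\overline{\Gamma_0}$ does not meet $D$. Hence all points of $\overline{\Gamma_0}$ off the axis, including $t$, are continuous transition points. The point $t$ is tricritical, which proves (iv). The same theorem, applied to $D\cap\Gamma$, shows that the component of $D$ which contains the line $z_2^*$ also has a tricritical point in its closure.

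\section{Conclusion}
\label{concl}
The main feature of the phase diagram predicted by Poland \cite{p84}, and found on the Bethe lattice by Oliveira and Stilck \cite{os11}, holds on the square lattice. The fluid-solid transition is continuous when the small particles have low activity and discontinuous when they have high activity. The two regimes can meet only at tricritical points, and at least one such point exists. The Bethe lattice relation $z_2\approx z_1^2$ for the coexistence line is asymptotically exact.

We have not shown that the tricritical point is unique, a question which Ref.~\cite{gkp24} also leaves open for the Blume-Capel model. Nor have we shown that there is a single transition for each $z_1\le W_0$. The jump of the densities is proved only for large $z_1$; on the rest of $D$ we obtain the jump of $\psi$ and the third state. The constants $\varepsilon$ and $W_0$ given by the proof are far from the numerical location of the tricritical point. The exponents, the reentrance and the density minima reported in Ref.~\cite{os15} are not addressed here.

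\appendix
\section{Decay of the weight of bad dominoes}

We prove Eq.~(\ref{key}). The plan is to show that a $-$ path along a strip of width $h$, with the highest boundary condition, has a cost per unit length much larger than $1/h$. We then improve this to $h^{-1/2}$ by comparing different widths. The use of strips, and the idea of pushing a path across a strip, come from Ref.~\cite{dt20}. There both a path and its dual impose extremal boundary conditions. This fails for occupied paths, and Eqs.~(\ref{ab}) and (\ref{band}) below take its place.

The point $z\in S$ is fixed. Positive constants $C$ and $c$ may depend on it, and $w$ denotes a large multiple of 4.

\subsection{Crossings and lines}

Let $v_w$ be the probability in $\mu^+$ of a lengthwise $-$ crossing of $[1,3w-1]\times[1,w-1]$. Then $v_w\to0$. Otherwise the FKG inequality, applied to four such rectangles, would give arbitrarily large $-$ circuits with positive probability. By tail triviality they would exist almost surely, and then $\mu^+=\mu^-$.

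The same argument and Eq.~(\ref{perc}) show that the probability of a lengthwise occupied crossing of $[0,3w]\times[0,w]$ tends to zero. By duality, a $+$ crossing in the short direction has probability tending to one. We now use the theorem of K\"ohler-Schindler and Tassion \cite{kst23}. It applies to any bond percolation on the square lattice which has the lattice symmetries and satisfies the FKG inequality. If a $6n\times2n$ rectangle is crossed in the short direction with probability $p$, then it is crossed lengthwise with probability at least $F(p)$, where $F$ is a universal increasing homeomorphism of $[0,1]$. Declaring an edge of sublattice $B$ open when both its ends are empty, we obtain
\begin{equation}
\mu^+(\text{lengthwise $+$ crossing of }[0,3w]\times[0,w])\to1 .
\label{rsw}
\end{equation}
Equivalently, occupied crossings in the short direction have probability tending to zero.

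Consider the cylinder of circumference $M$ in which rows $y=0$ and $y=h$ are empty walls. Let $P_h$ be its measure and $Z_h$ its partition function. A wall on an even row is the highest boundary condition, and a wall on an odd row is the lowest. A line is a closed path which winds around the cylinder. We define
\begin{equation}
a_h=\lim_M\frac1M\ln Z_h,\qquad c_h(E)=-\lim_M\frac1M\ln P_h(E),
\end{equation}
and call $c_h(E)$ the cost of $E$. The events $E$ will assert that a line of a given kind exists in a given band of rows. There are countably many of them, so we fix a subsequence of $M$ along which all these limits exist.

For even $h$, $P_h$ converges locally to the unique state of the infinite strip, which dominates $\mu^+$. We may glue lengthwise crossings of $3w\times w$ rectangles with vertical crossings of $w\times w$ squares, using Eq.~(\ref{rsw}) and the FKG inequality. For even $h$, and a band between two even rows at distance $m$, this gives
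\begin{equation}
c_h(\text{$+$ line in the band})\le C/m .
\label{cheap}
\end{equation}
For bounded $m$ it suffices to empty one row.

For even $h$ we put
\begin{equation}
\alpha(h)=c_h(\text{occupied line}),\qquad\beta(h)=c_h(\text{$-$ line}).
\end{equation}
By monotonicity, $\beta$ is nonincreasing. By symmetry, $\beta(h)$ is also the cost of a $+$ line between two odd walls at distance $h$, which is the least favorable boundary condition for that line. This gives an \emph{insertion bound}. Let $m$ be even, and condition on any configuration outside a band of at least $m+2$ rows. Then the band contains a line of a prescribed sign with probability at least $e^{-M\beta(m)-o(M)}$.

The two costs are related by
\begin{equation}
\beta(3m)\le2\alpha(m)+C/m .
\label{ab}
\end{equation}
To see this, require in $P_{3m}$ a $+$ line in rows $m$ to $2m$, at cost at most $C/m$. Given these rows, the two outer parts are independent and each is dominated by $P_m$. An occupied line in each of them therefore costs at most $2\alpha(m)$ in total. These two lines stop the exploration from the walls, so all $B$ sites of the middle rows belong to $U$. Equation~(\ref{shift2}) then converts the $+$ line into a $-$ line, which proves Eq.~(\ref{ab}).

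\subsection{A first lower bound}

Tile the torus by translates of $[0,5w]^2$, and call the translates of $[w,4w]^2$ cores. In each row of tiles, insert a $-$ line in rows $2w+1$ to $3w-1$. Each core then contains a crossing of the kind which defines $v_w$.

Now condition on the cores. In each row of tiles, require a $+$ line in rows $1$ to $w-1$ and another in rows $4w+1$ to $5w-1$. Require the corresponding vertical lines in each column of tiles. These events are increasing, so the FKG inequality and the insertion bound apply. There are $M/w$ lines in all, and the resulting event has probability at least $\exp\{-(M^2/w)[\beta(w/2)+o(1)]\}$.

On this event, the interior of each tile contains a $+$ circuit around its $-$ crossing. Given everything outside that interior, this has probability at most $v_w$, as is seen by conditioning on the outermost circuit. There are $(M/5w)^2$ tiles, so $25w\beta(w/2)\ge\ln(1/v_w)$. Therefore
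\begin{equation}
h\beta(h)\to\infty .
\label{first}
\end{equation}
From now on $e_w$ denotes any quantity which is $o[\beta(w/2)]$ as $w\to\infty$. By Eq.~(\ref{first}), $C/w$ is such a quantity.

\subsection{Every band admits a line of low cost}

Let $I$ be the band of rows $w$ to $4w$. We show that, uniformly in $h>4w$,
\begin{equation}
\gamma\equiv\min\{c_h(\text{$+$ line in }I),\,c_h(\text{occupied line in }I)\}\le e_w .
\label{band}
\end{equation}
Assume $\gamma>0$, and let $\ell$ be the smallest even integer with $\ell\gamma\ge2$. Since $\gamma$ is at most the cost of emptying a row, we have $\gamma\le C/\ell$.

Divide the bottom row of $I$ into $M/\ell$ windows of length $\ell$. An occupied line exists in $I$ exactly when no window is joined to the top of $I$ by a $+$ path in $I$. By the FKG inequality and translation invariance, a given window has no such path with probability at most $e^{-\gamma\ell+o(1)}<1/4$. The same holds with the two kinds of path exchanged. So a window is the start of crossings of both kinds with probability at least $1/2$. With probability at least $1/3$, this is true of at least a quarter of the windows.

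Choose a $+$ crossing and an occupied crossing alternately from these windows, and put $k=M/(8\ell)$. We see that the following event $G$ has probability at least $1/3$: rows $2w$ to $3w$ are crossed vertically by $k$ occupied paths, no two of which are joined by an occupied path in $I$. Given the configuration of these rows, $G$ is increasing in the remaining sites. Let $G'$ be the event that $G$ occurs and that $I$ contains one $+$ line below these rows and one above them. The FKG inequality and the insertion bound give
\begin{equation}
P_h(G')\ge\tfrac13\,e^{-2M\beta(w/2)-o(M)} .
\label{low}
\end{equation}

For an upper bound, condition on the lowest and the highest of these $+$ lines. Examine the sites of row $2w$ from left to right. For each, reveal its whole cluster of occupied paths, together with the empty $B$ sites which border it. At each stage the unexplored region between the lines has the highest boundary condition. Its law therefore dominates that of the cylinder with walls at rows $w$ and $4w$.

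Divide row $2w$ into $M/w$ segments of length $w$. A cluster which joins a segment to row $3w$ crosses one of four surrounding $3w\times w$ rectangles in the short direction. By Eq.~(\ref{rsw}), there are positive numbers $u_w\to0$ with the following property for large $M$. Whatever has been revealed, the current segment yields one more such cluster with probability at most $u_w$. On $G'$ at least $k$ such clusters are found, and $k$ clusters can be distributed among the segments in at most $2^{k+M/w}$ ways. Hence $P_h(G')\le2^{M/w}(2u_w)^k$. Comparison with Eq.~(\ref{low}) gives
\begin{equation}
\frac1{8\ell}\ln\frac1{2u_w}\le2\beta(w/2)+\frac{\ln2}{w}.
\end{equation}
Since $\gamma\le C/\ell$ and $u_w\to0$, this proves Eq.~(\ref{band}).

\subsection{Comparison of different widths}

In $P_h$, row $r$ is empty with probability $Z_rZ_{h-r}/Z_h$. Let $0<r<\min(h,h')$, with $h'-r$ even. Let $E$ be the event that there is a line of empty sites, on the sublattice of row $r$, in a given band contained in rows $r$ to $\min(h,h')$. Given the highest such line, the law below it is that of $P_{h'}$ conditioned on the sites of the line being empty. By the FKG inequality, this conditioning can only increase the probability that row $r$ is empty. Hence $Z_{h-r}/Z_h\ge P_h(E)\,Z_{h'-r}/Z_{h'}$, or
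\begin{equation}
(a_h-a_{h-r})-(a_{h'}-a_{h'-r})\le c_h(E).
\label{screen}
\end{equation}

The sequence $a_h$ is superadditive, so $\Pi=\lim a_h/h$ exists. Take even $r$ and even $m\le m'$. Using Eq.~(\ref{screen}) in both directions, together with Eq.~(\ref{cheap}), we find
\begin{equation}
|(a_{m+r}-a_m)-(a_{m'+r}-a_{m'})|\le C/m .
\end{equation}
Averaging over $m'=m,m+r,m+2r,\ldots$ gives $|a_{m+r}-a_m-r\Pi|\le C/m$. So $a_m-m\Pi$ has a limit $a_*$ along even $m$. We define
\begin{equation}
f_h=a_*+h\Pi-a_h,\qquad\text{so that}\quad|f_h|\le C/h\ \text{ for even }h .
\end{equation}
For odd $h$, $f_h$ is the free energy of the interface forced by the two walls.

We need two more cases of Eq.~(\ref{screen}), both with $h'=h+1$. For even $h$ and $r=1$ it gives
\begin{equation}
f_{h-1}+f_{h+1}\le\beta(h)+C/h .
\label{start}
\end{equation}
For odd $h>4w$ and $r=w$ it gives
\begin{equation}
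f_{h-w}\le f_h+c_h(\text{$+$ line in }I)+C/w .
\label{push}
\end{equation}
Also, let $E$ depend only on rows $0$ to $r$, with $r<h$. The Cauchy-Schwarz inequality for the sum over the configurations of row $r$ gives $[Z_hP_h(E)]^2\le Z_{2r}P_{2r}(E)\,Z_{2h-2r}$, that is,
\begin{equation}
c_{2r}(E)\le2c_h(E)+2f_h-f_{2r}-f_{2h-2r}.
\label{cs}
\end{equation}

Fix $K=24\times48$. By Eq.~(\ref{start}), one of the widths $h=Kw\pm1$ has $f_h\le\beta(Kw)/2+e_w$. Starting from it, replace $h$ by $h-w$ as long as $h>5w+1$ and the $+$ line attains the minimum in Eq.~(\ref{band}). By Eq.~(\ref{push}), each step increases $f_h$ by at most $e_w$. There are fewer than $K$ steps, so at the final width we still have
\begin{equation}
f_h\le\beta(Kw)/2+e_w .
\end{equation}
There are two possibilities at this width.
\begin{itemize}
\item An occupied line in $I$ costs at most $e_w$. Then Eq.~(\ref{cs}) with $r=4w$ gives $\alpha(8w)\le2f_h+e_w$, and Eq.~(\ref{ab}) gives $\beta(24w)\le4f_h+e_w$.
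\item A $+$ line in $I$ costs at most $e_w$, and $h=5w\pm1$. We apply Eq.~(\ref{cs}) with the rows counted from the odd wall, taking $r=h-w$. This produces a $+$ line between two odd walls, so $\beta(24w)\le\beta(2r)\le2f_h+e_w$.
\end{itemize}
In both cases
\begin{equation}
\beta(24w)\le2\beta(Kw)+o[\beta(w/2)] .
\label{ren}
\end{equation}

Put $w_n=4\times48^n$ and $b_n=\beta(w_n/2)$. For all large $n$, Eq.~(\ref{ren}) implies $b_{n+1}\le2b_{n+2}+b_n/96$. By Eq.~(\ref{first}), $48^nb_n\to\infty$, so there are arbitrarily large $n$ with $b_{n+1}\ge b_n/48$. For such an $n$ we get $b_{n+2}\ge b_{n+1}/4$, and by induction this holds for all larger $n$. Thus $b_n\ge c\,4^{-n}$. Since $\beta$ is monotone and $4<\sqrt{48}$, it follows that $\beta(h)\ge c\,h^{-1/2}$. By Eq.~(\ref{ab}),
\begin{equation}
\alpha(h)\ge c\,h^{-1/2}\qquad\text{for all large even }h .
\label{stretch}
\end{equation}

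It remains to return to the dominoes. If $[0,L]\times[0,2L]$ is bad, its left and right sides are joined by paths of both kinds. Split this event into at most $(L+1)^4$ events, according to the four endpoints of the two paths. If all reflected copies of one of these events occur, the paths join up. Every horizontal band of dominoes on the torus then contains a $+$ line and an occupied line.

Group these bands in threes, and condition on the rows which separate the groups. In each group there is an occupied line between two $+$ lines. Conditioning on the outermost $+$ lines shows that this has probability at most $P_{6L}(\text{occupied line})$. There are $M/(6L)$ groups and $M^2/(2L^2)$ dominoes. By subadditivity,
\begin{equation}
\zeta_L^{\rm bad}\le(L+1)^4\exp[-L\,\alpha(6L)/3].
\end{equation}
By Eq.~(\ref{stretch}) the right side tends to zero, which proves Eq.~(\ref{key}).

\begin{thebibliography}{99}
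\bibitem{ao54} S. Asakura and F. Oosawa, J. Chem. Phys. {\bf 22}, 1255 (1954).
\bibitem{d68} R. L. Dobrushin, Funct. Anal. Appl. {\bf 2}, 302 (1968).
\bibitem{gb02} W. Guo and H. W. J. Bl\"ote, Phys. Rev. E {\bf 66}, 046140 (2002).
\bibitem{p84} D. Poland, J. Chem. Phys. {\bf 80}, 2767 (1984).
\bibitem{le01} D.-J. Liu and J. W. Evans, J. Chem. Phys. {\bf 114}, 10977 (2001).
\bibitem{os11} T. J. Oliveira and J. F. Stilck, J. Chem. Phys. {\bf 135}, 184502 (2011); arXiv:1109.1141.
\bibitem{os15} T. J. Oliveira and J. F. Stilck, Phys. Rev. E {\bf 92}, 032101 (2015); arXiv:1504.07956.
\bibitem{ro19} N. T. Rodrigues and T. J. Oliveira, Phys. Rev. E {\bf 100}, 032112 (2019); arXiv:1909.00235.
\bibitem{fl92} D. Frenkel and A. A. Louis, Phys. Rev. Lett. {\bf 68}, 3363 (1992).
\bibitem{gmrt11} D. Galvin, F. Martinelli, K. Ramanan, and P. Tetali, SIAM J. Discrete Math. {\bf 25}, 894 (2011).
\bibitem{h26} Q. He, arXiv:2602.05294.
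\bibitem{ks82} R. Koteck\'y and S. B. Shlosman, Commun. Math. Phys. {\bf 83}, 493 (1982).
\bibitem{gz01} H.-O. Georgii and V. Zagrebnov, J. Stat. Phys. {\bf 102}, 35 (2001).
\bibitem{gkp24} T. S. Gunaratnam, D. Krachun, and C. Panagiotis, Probab. Math. Phys. {\bf 5}, 785 (2024); arXiv:2210.13394.
\bibitem{dst17} H. Duminil-Copin, V. Sidoravicius, and V. Tassion, Commun. Math. Phys. {\bf 349}, 47 (2017).
\bibitem{dt20} H. Duminil-Copin and V. Tassion, Moscow Math. J. {\bf 20}, 711 (2020); arXiv:1901.08294.
\bibitem{ghm01} H.-O. Georgii, O. H\"aggstr\"om, and C. Maes, in {\it Phase Transitions and Critical Phenomena}, Vol. 18 (Academic, 2001); arXiv:math/9905031.
\bibitem{fils78} J. Fr\"ohlich, R. Israel, E. H. Lieb, and B. Simon, Commun. Math. Phys. {\bf 62}, 1 (1978).
\bibitem{b09} M. Biskup, in {\it Methods of Contemporary Mathematical Statistical Physics}, Lecture Notes in Mathematics Vol. 1970 (Springer, 2009).
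\bibitem{vdb93} J. van den Berg, Commun. Math. Phys. {\bf 152}, 161 (1993).
\bibitem{bs94} J. van den Berg and J. E. Steif, Stochastic Process. Appl. {\bf 49}, 179 (1994).
\bibitem{ag91} M. Aizenman and G. Grimmett, J. Stat. Phys. {\bf 63}, 817 (1991).
\bibitem{d68b} R. L. Dobrushin, Theory Probab. Appl. {\bf 13}, 197 (1968).
\bibitem{n92} S. B. Nadler, {\it Continuum Theory: An Introduction} (Dekker, 1992), Chap. V.
\bibitem{kst23} L. K\"ohler-Schindler and V. Tassion, Duke Math. J. {\bf 172}, 809 (2023), Theorem 1; arXiv:2011.04618.
\end{thebibliography}

\end{document}
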